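\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathrm T}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Symplectic groupoid, Grassmannians, and closed Riemann surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
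\maketitle

\begin{abstract}
We embed the symplectic groupoid of unipotent upper-triangular $n\times n$ matrices into a one-parameter family of smooth symplectic varieties, covered by cluster charts up to codimension two. The quiver $Q_n$ is obtained from that of the Grassmannian $\Gr(n,2n)$ by gluing opposite frozen vertices; $Q_3$ has type $X_7$. The mapping class group of the sphere with $2n$ punctures acts faithfully by cluster transformations. For every $g=n-1\ge2$ we prove that the $SL_2$-character variety of the closed surface of genus $g$, modulo the hyperelliptic involution, is the Hamiltonian reduction of this cluster variety by the condition $\rank(\mathbb A+\mathbb A^\T)\le4$. In genus three no reduction is needed: we prove a conjecture of Chekhov and Shapiro, identify the ring of invariant functions with an upper cluster algebra, and obtain a symplectic resolution of the quotient.
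\end{abstract}

\section{Introduction}

\begin{itemize}
\item
Let $\A_N$ be the space of complex unipotent upper-triangular $N\times N$ matrices, viewed as Gram matrices of bilinear forms. The changes of basis that preserve this shape form Bondal's symplectic groupoid \cite{Bondal}. It endows $\A_N$ with the \emph{reflection} Poisson bracket, which is invariant under an action of the braid group. The same bracket is the Goldman bracket of the geodesic functions attached to a chain of loops on a surface \cite{NR,ChF}. When the surface has holes, an ideal triangulation provides cluster coordinates. A closed surface has no such triangulation.

\item
Chekhov and Shapiro \cite{CS} proposed to describe the closed surface of genus $g=n-1$ by an arrow of the groupoid for $\A_n$, whose source and target describe two halves of the surface. They added one vertex to the quiver of the groupoid. For $n=3$ they obtained the exceptional quiver $X_7$ and a cluster description of the Teichm\"uller space of genus two, later quantized in \cite{flower}. For $n=4$, on the basis of computer calculations, they conjectured that a quiver with $13$ vertices describes a $\ZZ_2$-quotient of the genus three character variety when its Casimir element equals $-1$. For $n\ge5$ they proposed a Hamiltonian reduction by a rank condition, and checked that this condition is braid invariant for $n=5$.

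Reductions by the rank condition for surfaces with holes are studied in \cite{leaves,Choi}. Log-canonical coordinates for closed surfaces, obtained by cutting along curves, are constructed in \cite{BKP}. To our knowledge, the proposal of \cite{CS} has not been carried out in any genus $g\ge3$.

\item
We carry it out in all genera. Our starting point is that an arrow of the groupoid, together with a number $t$, defines a single matrix $U\in\A_{2n}$ with an isotropic subspace $W$ of dimension $n$. Generically $W$ determines $U$, and the subspaces that occur are those whose opposite frozen Pl\"ucker coordinates agree. The cluster structure of $\Gr(n,2n)$ then descends, and the glued frozen variables become mutable. The cyclic symmetry of the Grassmannian turns out to be a braid. This reduces every calculation to one generator of the braid group, and none of the proofs needs a computer.

\item
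Two limitations should be stated. As in \cite{CS}, we describe the quotient of the character variety $X_g$ by the hyperelliptic involution $\iota$, and the group that acts is the centralizer of $\iota$. For $g\ge3$ this is less than $X_g$ with its full mapping class group. Also, for odd $g$ the Casimir element equals $-1$, so the cluster coordinates are not all positive on the Teichm\"uller space.

\item
We prove the following results.
\begin{itemize}
\item For every $n\ge3$, gluing opposite frozen vertices of $\Gr(n,2n)$ gives a cluster structure on the variety of pairs $(U,W)$. The entries of $U$ obey the reflection bracket and are positive Laurent polynomials in every cluster. The upper cluster algebra is the integral closure of the algebra they generate (Theorem~\ref{th:cluster}).
\item The mapping class group of the sphere with $2n$ punctures embeds into the cluster modular group (Corollary~\ref{co:faithful}).
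\item For every $g\ge2$, the variety $X_g/\iota$ with its Goldman bracket is the Hamiltonian reduction of this cluster variety by the rank condition. The null leaves are Lagrangian Grassmannians (Theorem~\ref{th:reduction}).
\item The genus three conjecture of \cite{CS} holds. Moreover, $X_3/\iota$ has a projective symplectic resolution, and its coordinate ring is an upper cluster algebra (Theorem~\ref{th:three}). By contrast, $X_3$ itself has no symplectic resolution \cite{BS}.
\end{itemize}
\end{itemize}

\section{Completing the symplectic groupoid}

Throughout, $n\ge3$, $N=2n$, and $V=\CC^N$ has the basis $e_1,\dots,e_N$. We regard $U\in\A_N$ as the form $U(x,x')=x^\T Ux'$. For $j<k$ we write $G_{j,k}=G_{k,j}=U(e_j,e_k)$. The operator $S=U^{-1}U^\T$ satisfies $U(x,Sx')=U(x',x)$.

\subsection{Isotropic subspaces}

For $t\in\CC^*$, let $\wh Y_t$ be the variety of pairs $(U,W)\in\A_N\times\Gr(n,V)$ such that
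\begin{equation}\label{def}
U(w,w')=0,\qquad U(x,w)=t\,U(w,x)\qquad\text{for all } w,w'\in W,\ x\in V.
\end{equation}
The projection $\pi:\wh Y_t\to\A_N$ is a projective morphism.

Suppose that $W=\{(x,Bx)\}$ is the graph of $B\in GL_n$, and write $U=\left(\begin{smallmatrix}\mathbb A&M\\0&\wt{\mathbb A}\end{smallmatrix}\right)$. Then \eqref{def} is equivalent to
\[
B^\T\wt{\mathbb A}B=-t\,\mathbb A^\T,\qquad M=(t\mathbb A^\T-\mathbb A)B^{-1}.
\]
After rescaling $B$ and reversing the order of one basis, the first equation is the groupoid condition. Thus the space of arrows of the groupoid for $\A_n$ is an open subset of $\wh Y_t$, for every $t$.

Let $\mathcal E_t$ be the space of pairs $(F,W)$ that satisfy \eqref{def} with $F$ an arbitrary bilinear form. It is a vector bundle of rank $2n^2$ over $\Gr(n,V)$.

\begin{lemma}\label{lm:smooth}
{\rm(i)} The operator $S$ acts on $W$ as $t^{-1}$ and on $V/W$ as $t$. Hence $(S-t)(S-t^{-1})=0$, and $U$ determines $W$ if $t^2\ne1$.

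{\rm(ii)} The action map $GL(V)\times\wh Y_t\to\mathcal E_t$ is smooth, and $\wh Y_t$ is smooth of pure dimension $n(n-1)$.
\end{lemma}

\begin{proof}
(i) For $w\in W$ we have $U(x,Sw)=t^{-1}U(x,w)$ and $U(w,(S-t)x)=0$. The orthogonal of $W$ is $W$ itself.

(ii) The map $(h,U)\mapsto h^\T Uh$ from $GL(V)\times\A_N$ to the space of all forms is a submersion, as observed in \cite{Bondal}. Indeed, a matrix $Z$ that annihilates the image of its differential at $(1,U)$ is lower triangular and satisfies $ZU^\T+Z^\T U=0$. The first term is lower triangular and the second is upper triangular, and both have the diagonal of $Z$. So $Z=0$. The map in the statement is a base change of this submersion. It has relative dimension $n(2n-1)$, and $\dim\mathcal E_t=3n^2$.
\end{proof}

\subsection{Braid group action}

Fix $\theta\in\CC^*$ and put
\[
C=\theta^{2n},\qquad t=(-1)^nC .
\]
Write $W$ as the row space of a matrix with columns $w_1,\dots,w_N\in\CC^n$. Define $v_k$ and $w_k$ for all $k\in\ZZ$ by
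\[
w_k=(-\theta)^kv_k,\qquad v_{k+N}=(-1)^{n-1}v_k,\qquad\text{so that}\quad w_{k+N}=-t\,w_k .
\]
For $K=\{k_1<\dots<k_n\}$ with $k_n<k_1+N$, the minor $\Delta_K=\det(v_{k_1},\dots,v_{k_n})$ depends only on $K$ modulo $N$. We abbreviate $\Delta_j=\Delta_{[j,j+n-1]}$.

Let $1\le j<N$ and $a=G_{j,j+1}$. The braid generator $\sigma_j$ rewrites $U$ and $W$ in the basis in which $(e_j,e_{j+1})$ is replaced by $(ae_j-e_{j+1},e_j)$. For $k\ne j,j+1$ this gives
\begin{equation}\label{sigma}
v_j\mapsto\theta v_{j+1},\quad v_{j+1}\mapsto av_{j+1}-\theta^{-1}v_j,\qquad
G_{j,k}\mapsto aG_{j,k}-G_{j+1,k},\quad G_{j+1,k}\mapsto G_{j,k}.
\end{equation}
The other vectors and entries are unchanged. In particular, every $G_{j,k}$ is a braid translate of $G_{1,2}$.

On the plane $\langle e_j,e_{j+1}\rangle$, this change of basis is an isometry with trace $a$ and determinant $1$. It lies in the group $H_a$ of operators $\alpha+\beta\sigma_j$ with $\alpha^2+a\alpha\beta+\beta^2=1$. These are also isometries of the plane, so they define changes of basis that preserve $\wh Y_t$ and $a$. The generator $\sigma_j-a/2$ of $H_a$ gives a vector field $\xi_j$ on $\wh Y_t$:
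\begin{equation}\label{xi}
\begin{aligned}
\xi_jv_j&=\theta v_{j+1}-\tfrac a2v_j,&\xi_jv_{j+1}&=\tfrac a2v_{j+1}-\theta^{-1}v_j,\\
\xi_jG_{j,k}&=\tfrac a2G_{j,k}-G_{j+1,k},\qquad&\xi_jG_{j+1,k}&=G_{j,k}-\tfrac a2G_{j+1,k}.
\end{aligned}
\end{equation}
The reflection bracket on $\A_N$ is braid invariant and satisfies $\{G_{1,2},\cdot\}=\xi_1$ \cite{Bondal}. These two properties determine it, and fix our normalization.

\begin{lemma}\label{lm:flow}
Let $D\subset\wh Y_t$ be irreducible and closed.

{\rm(i)} If all $\xi_j$ are tangent to $D$, then no $\Delta_K$ vanishes identically on $D$.

{\rm(ii)} If $\sigma_j^mD=D$ for some $m>0$, and $G_{j,j+1}$ takes a value outside $[-2,2]$ on $D$, then $\xi_j$ is tangent to $D$.
\end{lemma}

\begin{proof}
(i) Let $K$ contain exactly one of $j,j+1$, and let $K'$ be obtained by exchanging them. By \eqref{xi}, $\xi_j\Delta_K$ is a nonzero constant times $\Delta_{K'}$ plus a multiple of $\Delta_K$. So the family of sets $K$ with $\Delta_K|_D=0$ is invariant under all permutations. It does not contain all sets, hence it is empty.

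(ii) The points of $D$ with $a\notin[-2,2]$ form a nonempty open set in the classical topology, so they are Zariski dense. At such a point $\sigma_j^m$ has infinite order in $H_a\cong\CC^*$. Therefore $D$ contains the whole $H_a$-orbit.
\end{proof}

\subsection{Solving the compatibility condition}

Let $\wh Y_t^\circ$ be the open set on which all $\Delta_j$ are nonzero. It is dense, by Lemma~\ref{lm:flow}(i) applied to the components of $\wh Y_t$.

\begin{theorem}\label{th:solve}
The map $(U,W)\mapsto W$ identifies $\wh Y_t^\circ$ with the set of $W$ such that $\Delta_{j+n}=\kappa\Delta_j\ne0$ for all $j$, with a common sign $\kappa=\pm1$. For $\kappa=1$ the inverse map is
\begin{equation}\label{G}
G_{j,k}=\sum_{m=\max(j,k-n)}^{\min(k,j+n)}\theta^{2m-j-k}\,
\frac{\Delta_{[m-n,m]\setminus j}\;\Delta_{[m,m+n]\setminus k}}{\Delta_m\Delta_{m+1}},\qquad j<k .
\end{equation}
\end{theorem}

\begin{proof}
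For $1\le j\le n$ consider the vectors $f^j,h^j\in W$ with coordinates
\[
f^j_k=(-\theta)^k\det(v_{j-n+1},\dots,v_{j-1},v_k),\qquad h^j_k=(-\theta)^k\det(v_k,v_{j+1},\dots,v_{j+n-1}).
\]
They are supported on $[j,j+n]$ and on $[1,j]\cup[j+n,N]$ respectively. Write $x=x'+x''$ for the splitting into the first and last $n$ coordinates. Every upper-triangular form $F$ that satisfies \eqref{def} obeys
\begin{equation}\label{split}
F(f',h')=F(f,h')=-F(f,h'')=-t^{-1}F(h'',f'')\qquad (f,h\in W).
\end{equation}
For $F=U$, $f=f^j$ and $h=h^j$, this reads $f^j_{j+n}h^j_{j+n}=-t\,f^j_jh^j_j$, that is,
$\Delta_{j+n}\Delta_{j+1}=\Delta_{j+n+1}\Delta_j$. So $\Delta_{j+n}/\Delta_j$ is constant for $1\le j\le n+1$. Its first and last values are reciprocal, so it equals $\pm1$.

For uniqueness, let $F$ be the difference of two solutions with the same $W$. It is strictly upper triangular. Take $f=f^j$ and $h=h^k$ in \eqref{split}. The left side vanishes for $j\ge k$ and the right side for $k\ge j$, so both always vanish. Each of the four families $(f^j)'$, $(f^j)''$, $(h^j)'$, $(h^j)''$ is a triangular basis of $\CC^n$. Hence both diagonal blocks of $F$ vanish. Then $F(x',f'')=F(x',f)=tF(f,x')=0$, and $F=0$.

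For existence we may assume $\kappa=1$, since $e_1\mapsto-e_1$ changes the sign of $\kappa$. Define $G_{j,k}$ by \eqref{G} for all $j\le k\le j+N$. The periodicity $\Delta_{m+n}=\Delta_m$ gives $G_{j,j}=1$. The substitution $m\mapsto m+n$ gives $G_{k,j+N}=G_{j,k}$. Cramer's rule $\sum_{k=m}^{m+n}(-1)^k\Delta_{[m,m+n]\setminus k}\,v_k=0$ gives
\[
0=\sum_{k=j}^{j+N}G_{j,k}w_k=\sum_{k=j}^{N}G_{j,k}w_k-t\sum_{k=1}^{j}G_{k,j}w_k ,\qquad 1\le j\le N.
\]
This is the second condition in \eqref{def}. For $t^2\ne1$ it implies the first, because $U(w,w')=t^2U(w,w')$. For fixed $v_k$ the first condition is polynomial in $\theta^{\pm1}$, so it holds for all $\theta$.
\end{proof}

\begin{remark}
Formula \eqref{G} factors a self-adjoint difference operator of order $2n$ through the operator of order $n$ that annihilates the sequence $w_k$. The correspondence between operators of the latter kind and points of Grassmannians is that of \cite{MOST,Krichever}.
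\end{remark}

Let $Y_\theta$ be the closure of the locus $\kappa=1$. Then $\wh Y_t$ is the disjoint union of $Y_\theta$ and its image under $e_1\mapsto-e_1$. The braid group preserves $Y_\theta$, since $\sigma_j$ fixes $\Delta_j$ and $\Delta_{j+n}$.

\begin{lemma}\label{lm:sphere}
The braid $\rho=\sigma_{N-1}\circ\dots\circ\sigma_1$ acts by the cyclic shift $v_k\mapsto\theta v_{k+1}$. The braid group acts on $Y_\theta$ through the mapping class group $\Mod_{0,N}$ of the sphere with $N$ punctures.
\end{lemma}

\begin{proof}
The braid $\rho$ produces the basis $(G_{1,2}e_1-e_2,\dots,G_{1,N}e_1-e_N,e_1)$. Its Gram matrix is the cyclic shift of $U$. The new coordinates of $x\in W$ are $-x_2,\dots,-x_N$ and $U(e_1,x)=tU(x,e_1)=tx_1$. So $w_k\mapsto-w_{k+1}$, as claimed. In particular $\rho^N$ acts trivially.

By the standard presentation of $\Mod_{0,N}$ \cite{FM}, it remains to show that $\sigma_1\circ\dots\circ\sigma_{N-1}$ acts as $\rho^{-1}$. This braid produces a basis $(e,e_1,\dots,e_{N-1})$ in which $U(e_k,e)=0$ for $k<N$, and $e_N$ occurs in $e$ with coefficient $-1$. These conditions give $e=-Se_N$. By Lemma~\ref{lm:smooth}(i),
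\[
U(e,e_k)=-U(e_k,S^2e_N)=U(e_k,e_N)=G_{k,N}\qquad(k<N).
\]
So the Gram matrix is shifted backwards. This proves the relation when $t^2\ne1$, because $U$ then determines $W$. It follows for all $\theta$ by continuity, using \eqref{G}.
\end{proof}

\section{The quiver $Q_n$ and its cluster variety}

\subsection{Gluing frozen vertices}

Two $n$-subsets $K,K'$ of $\ZZ/N$ are \emph{weakly separated} if $K\setminus K'$ and $K'\setminus K$ lie in disjoint arcs of the circle. Let $\K$ be a maximal collection of pairwise weakly separated $n$-subsets. Its quiver is built from cycles of half-arrows. For each $(n-1)$-set $J$, join the members $J\cup i$ of $\K$ into a cycle, in increasing order of $i$. For each $(n+1)$-set $L$, join the members $L\setminus i$ into a cycle, in decreasing order of $i$. Then cancel opposite arrows. We use the following facts from \cite{Scott,OPS}.
\begin{itemize}
\item $\K$ has $n^2+1$ members. They include the $N$ cyclic intervals, which are the frozen vertices. Half-integer weights occur exactly between consecutive intervals.
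\item The locus in $\Gr(n,N)$ where $\Delta_K\ne0$ for all $K\in\K$ is a torus with homogeneous coordinates $\Delta_K$.
\item Any two such collections are connected by \emph{square moves}. A square move is a mutation at a vertex $J\cup\{i,k\}$ with four neighbors $J\cup\{i,j\}$, $J\cup\{j,k\}$, $J\cup\{k,l\}$, $J\cup\{i,l\}$. Its exchange relation is a three-term Pl\"ucker relation.
\end{itemize}
The mutation rule also holds for arrows between frozen vertices. Indeed, a square move only reverses the arrows at the mutated vertex and the four half-arrows on the outer sides of the triangles around it.

Now glue each cyclic interval to its complement, add up the arrows, and declare all vertices mutable. We obtain a quiver $Q_n(\K)$ with $n^2-n+1$ vertices and an integer matrix $\varepsilon$, where $\varepsilon_{uv}$ is the signed number of arrows from $u$ to $v$. The cluster variable $x_u$ is the corresponding Pl\"ucker coordinate on $Y_\theta$. We adjoin $\theta$ as an invertible frozen variable, with a double arrow to it from each of the $n$ glued vertices. The associated Poisson coordinates are
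\begin{equation}\label{y}
y_u=\prod_vx_v^{\varepsilon_{uv}}\quad(u\text{ not glued}),\qquad y_u=\theta^2\prod_vx_v^{\varepsilon_{uv}}\quad(u\text{ glued}).
\end{equation}
The quiver is a sum of cycles, so the $y_u$ have degree zero in the $x_v$, and $\prod_uy_u=C$.

The four neighbors in a square move all contain $J\ne\emptyset$, so no two of them are glued. Hence square moves commute with gluing, and all the seeds $Q_n(\K)$ are mutation equivalent. We write $Q_n$ for their mutation class.

Let $\TT_\theta\subset Y_\theta$ be the locus where all the $x_u$ are nonzero. By Theorem~\ref{th:solve} it is a torus of dimension $n(n-1)$. It is dense by Lemma~\ref{lm:flow}(i), so $Y_\theta$ is irreducible. Let $\mathcal U_\theta$ be the algebra of rational functions on $Y_\theta$ that are Laurent polynomials in every cluster of $Q_n$. This is the degree zero part of the upper cluster algebra at the given value of $\theta$.

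\begin{theorem}\label{th:cluster}
Let $n\ge3$ and $\theta\in\CC^*$.
\begin{itemize}
\item[\rm(i)] The group $\Mod_{0,N}$ acts on the variables $y_u$ by cluster transformations.
\item[\rm(ii)] The matrix $\varepsilon$ has corank one, and $\TT_\theta$ is a finite cover of the level set $\prod_uy_u=C$. The bracket $\{y_u,y_v\}=\varepsilon_{vu}y_uy_v$ is nondegenerate on $\TT_\theta$ and induces the reflection bracket on the $G_{j,k}$.
\item[\rm(iii)] In every seed, every braid translate of $G_{1,2}$ is a Laurent polynomial in the cluster variables and $\theta$ with nonnegative integer coefficients. It also belongs to $\ZZ_{\ge0}[y_u^{\pm1/2}]$.
\item[\rm(iv)] The braid translates of $\TT_\theta$ cover $Y_\theta$ up to codimension two. They contain every point at which no $G_{j,j+1}$ lies in $[-2,2]$.
\item[\rm(v)] The variety $Y_\theta$ is symplectic, and $\OO(Y_\theta)=\mathcal U_\theta$. This ring is the integral closure of $\CC[G_{j,k}]$ in the function field of $Y_\theta$.
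\end{itemize}
\end{theorem}

The proof occupies the rest of this section. Until Section~\ref{ss:upper}, we treat $\theta$ as a variable.

\subsection{Expressing $G_{1,2}$}

We use the collection of \emph{rectangles}, which consists of $[1,n]$ and the sets
\[
K_{r,s}=[1,r]\cup[r+s+1,n+s],\qquad 0\le r<n,\quad1\le s\le n .
\]
Its cycles are the triangles $K_{r+1,s}\to K_{r,s}\to K_{r,s+1}$ and $K_{r+1,s-1}\to K_{r+1,s}\to K_{r,s}$, together with two long cycles, for $J=[1,n-1]$ and $L=[1,n+1]$. Put
\[
p_s=\Delta_{\{1\}\cup[s+2,n+s]},\qquad\wt p_s=\Delta_{\{2\}\cup[s+2,n+s]},\qquad
\ell_s=\Delta_{K_{2,s}},\qquad m_s=\ell_s\Delta_{s+2}.
\]
The variables $p_1,\dots,p_n$ belong to the cluster, and $p_n=\Delta_{n+2}=\Delta_2=\wt p_1$. Every other cluster variable is labeled by a set containing both or neither of $1,2$. The complete list of arrows at $p_1,\dots,p_n$ is
\begin{equation}\label{arrows}
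p_s\to p_{s+1},\quad p_{s+1}\to\ell_s\to p_s,\quad p_{s+1}\to\Delta_{s+2}\to p_s\quad(1\le s<n),\qquad p_1\to p_n,\qquad p_n\Rightarrow\theta .
\end{equation}
At the glued vertex $p_n$, the half-arrows joining it to $\Delta_3$ cancel, and those joining it to $\Delta_1=\Delta_{n+1}$ add up. Below, an arrow to or from $m_s$ stands for a pair of arrows, to or from $\ell_s$ and $\Delta_{s+2}$.

\begin{example}\label{ex:X7}
For $n=3$ the remaining arrows are $\ell_1\to\ell_2\to\Delta_3\to\Delta_1\to\ell_1$. Mutation at $p_2$ leaves three triangles with the common vertex $p_2$ and the double arrows $p_1\Rightarrow p_3$, $\ell_2\Rightarrow\Delta_3$, $\Delta_1\Rightarrow\ell_1$. This is $X_7$. For $n=2$ the same gluing gives the Markov quiver.
\end{example}

The three-term Pl\"ucker relations and \eqref{G} give
\begin{equation}\label{pl}
p_s\wt p_{s+1}=m_s+p_{s+1}\wt p_s\quad(1\le s<n),\qquad G_{1,2}=\frac{\theta\,\wt p_n+\theta^{-1}p_1}{p_n}.
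\end{equation}
Set $\tau_0=\theta p_n/p_1$, $\tau_n=\tau_0^{-1}$, and $\tau_s=\theta m_s/(p_sp_{s+1})$ for $1\le s<n$. Then \eqref{pl} and \eqref{arrows} yield
\begin{equation}\label{tel}
\theta\,\wt p_r/p_r=\tau_0+\dots+\tau_{r-1},\qquad G_{1,2}=\tau_0+\dots+\tau_n,\qquad y_{p_s}=\tau_{s-1}/\tau_s .
\end{equation}
So $G_{1,2}=\langle y_{p_1}\cdots y_{p_n}\rangle$, where, following \cite{CS},
\[
\langle z_1\cdots z_k\rangle=(z_1\cdots z_k)^{1/2}\Bigl(1+\frac1{z_1}+\frac1{z_1z_2}+\dots+\frac1{z_1\cdots z_k}\Bigr).
\]

\subsection{Braids as cluster transformations}

Call two seeds \emph{equivalent} if an isomorphism of their quivers, with $\theta$ omitted, matches the variables $y_u$ exactly and the variables $x_u$ up to powers of $\theta$ (compare \cite{Fraser}). Equivalence is preserved by mutations. We show that the pullback of the initial seed by any braid is equivalent to a seed of $Q_n$. This proves Theorem~\ref{th:cluster}(i), in view of Lemma~\ref{lm:sphere}.

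The braid group is generated by $\rho$ and $\sigma_1$. The pullback of $Q_n(\K)$ by $\rho$ is equivalent to $Q_n(\K+1)$, which is reached by square moves.

For $\sigma_1$, mutate successively at $p_1,\dots,p_{n-1}$. This is a form of the twist along a cycle used in \cite{CS}. When its turn comes, $p_s$ has only the arrows $m_s\to p_s$, $p_s\to p_{s+1}$ and $p_s\to\wt p_s$. By \eqref{pl}, the new variable is $\wt p_{s+1}$. The mutation reverses these arrows, creates $m_s\to\wt p_s$, and cancels $p_{s+1}\to m_s$. Nothing else changes.

The final quiver is therefore the initial one with each $p_s$ replaced by $\wt p_s$, except that the double arrow from this cycle to $\theta$ now starts at $\wt p_1$ rather than at $\wt p_n$. By \eqref{sigma}, we have $\sigma_1^*p_s=\theta\wt p_s$, and $\sigma_1$ fixes the other cluster variables. The monomial $y_u$ has total degree $2$ in $p_1,\dots,p_n$ for $u=p_1$, degree $-2$ for $u=p_n$, and degree $0$ otherwise. Hence the Poisson coordinates of the final seed are exactly the $\sigma_1^*y_u$.

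\subsection{Casimir element and Poisson bracket}

By \eqref{tel}, $G_{1,2}^2$ belongs to the field $\CC(y)$ generated by the $y_u$. This field is preserved by mutations, hence by braids. So it contains the square of every braid translate of $G_{1,2}$.

Let $\chi$ be an integer vector with $\varepsilon\chi=0$. The action $x_u\mapsto\lambda^{\chi_u}x_u$ of $\CC^*$ fixes all $y_u$, hence all $G_{j,k}$. For $t^2\ne1$ these functions separate the points of $\TT_\theta$. Thus the action on $\TT_\theta$ is trivial, and $\chi$ is constant. So $\varepsilon$ has corank one. It follows that $\TT_\theta$ is a finite cover of the level set of $C$, and that the bracket on it is nondegenerate.

By \eqref{y}, the Hamiltonian vector field of $\log y_u$ is $x_u\partial/\partial x_u$. By \eqref{tel},
$2\log\tau_s=\sum_{r>s}\log y_{p_r}-\sum_{r\le s}\log y_{p_r}$. Therefore the Hamiltonian vector field of $G_{1,2}$ annihilates all cluster variables other than the $p_r$, and sends $p_r$ to
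\[
\frac{p_r}2\Bigl(\sum_{s<r}\tau_s-\sum_{s\ge r}\tau_s\Bigr)=\theta\,\wt p_r-\frac12G_{1,2}\,p_r .
\]
By \eqref{xi}, this vector field is $\xi_1$. The bracket is invariant under cluster transformations, hence under braids. It thus has both properties that determine the reflection bracket. This proves (ii).

\subsection{Positivity}

We exhibit $G_{1,2}$ as a coefficient of a cluster variable in a larger cluster algebra. The device is modeled on the Baxter operator of \cite{SS}.

Add a mutable vertex $*$ and a frozen vertex $z$, with arrows $p_n\to*\to p_1$ and $*\to z$. Mutate at $*,p_1,\dots,p_n$ in this order. Let $P_0,P_1,\dots,P_n$ be the new cluster variables, evaluated at $x_*=1$.

The first mutation gives $P_0=p_n+zp_1=\wt p_1+zp_1$. It cancels $p_1\to p_n$ and creates $p_n\to z$. For $1\le s<n$, the vertex $p_s$ has, when its turn comes, only the arrows $m_s\to p_s$, $p_s\to p_{s+1}$ and $p_s\to P_{s-1}$. By induction and \eqref{pl},
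\[
P_s=\frac{m_s+p_{s+1}P_{s-1}}{p_s}=\wt p_{s+1}+zp_{s+1}.
\]
At the last step the arrows at $p_n$ are $P_0\to p_n$, $p_n\to P_{n-1}$, $p_n\to z$ and $p_n\Rightarrow\theta$. Hence
\begin{equation}\label{baxter}
P_n=\frac{P_0+\theta^2zP_{n-1}}{p_n}=1+\theta z\,G_{1,2}+\theta^2z^2 .
\end{equation}

Cluster variables are Laurent polynomials with nonnegative integer coefficients in every seed \cite{LS,GHKK}. Apply this to $P_n$ in a seed obtained by mutating only at vertices of $Q_n$. At $x_*=1$, the variables at these vertices are the cluster variables of $Q_n$, and they do not depend on $z$. The coefficient of $z$ in \eqref{baxter} shows that $G_{1,2}$ is a positive Laurent polynomial in every seed of $Q_n$. By (i), so is every braid translate $G$.

Finally, fix a seed, and consider the group of rescalings of its cluster variables and of $\theta$ that fix all $y_u$. Since $G^2\in\CC(y)$, this group multiplies $G$ by signs. So the square of each monomial of $G$ is a monomial in the $y_u$, and so is the ratio of any two of them. This proves (iii).

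\subsection{The upper cluster algebra}\label{ss:upper}

Fix $\theta$. The complement of the union of the braid translates of $\TT_\theta$ is closed and braid invariant. Let $D$ be one of its finitely many irreducible components. Then $D$ is preserved by a power of each $\sigma_j$. Since $D$ misses $\TT_\theta$, Lemma~\ref{lm:flow}(i) shows that some $\xi_j$ is not tangent to $D$. By Lemma~\ref{lm:flow}(ii), the function $G_{j,j+1}$ is then constant on $D$, with value in $[-2,2]$.

If $D$ were a divisor, it would be a component of a level set of $G_{j,j+1}$, which is nonconstant by \eqref{tel}. But $\xi_j$ preserves this function, so it would be tangent to $D$. This proves (iv).

The symplectic forms on the translates of $\TT_\theta$ agree on overlaps. By (iv) and the smoothness of $Y_\theta$, they extend to a symplectic form on $Y_\theta$. The translates are cluster charts, so (iv) also gives $\mathcal U_\theta\subset\OO(Y_\theta)$. Since $\pi$ is proper and $Y_\theta$ is normal, $\OO(Y_\theta)$ is the integral closure of $\CC[G_{j,k}]$ in the function field. The ring $\mathcal U_\theta$ is integrally closed, and it contains the $G_{j,k}$ by (iii). Hence $\OO(Y_\theta)\subset\mathcal U_\theta$. This completes the proof of Theorem~\ref{th:cluster}.\qed

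\section{Cluster description of closed Riemann surfaces}

\subsection{Geodesic functions}\label{ss:geo}

We recall the dictionary of \cite{NR,ChF}, in the algebraic form given in \cite{FW}. Let $\Sigma$ be a closed surface of genus $g=n-1$, with a hyperelliptic involution $\iota$. The quotient is a sphere with $N$ branch points. Join a base point of the sphere to the branch points by a star of arcs. The preimage of the star consists of paths $\gamma_1,\dots,\gamma_N$ with common endpoints. Each is reversed by $\iota$, and their complement is two discs. So the $SL_2(\CC)$-character variety $X_g$ is the quotient by $SL_2\times SL_2$ of the variety of tuples $M_1,\dots,M_N\in SL_2$ with
\begin{equation}\label{faces}
M_1M_2^{-1}M_3\cdots M_N^{-1}=M_1^{-1}M_2M_3^{-1}\cdots M_N=\eta ,
\end{equation}
where $\eta=1$. Replacing $M_1$ by $-M_1$ identifies this variety with the one for $\eta=-1$, and we allow either sign. The variety $X_g$ is irreducible and normal of dimension $6g-6$, and the Goldman bracket is generically nondegenerate \cite{Goldman,BS}.

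Let $\overline M$ be the adjugate of a $2\times2$ matrix $M$. Give the space $\CC^4$ of these matrices the inner product $(M,M')=\tr M\overline{M'}$. Then $SL_2\times SL_2$ acts through $SO_4$, and $\iota$ acts by $M\mapsto\overline M$, which has determinant $-1$. By the first fundamental theorem for $O_4$, the geodesic functions
\[
G_{j,k}=\tr M_jM_k^{-1}
\]
generate $\OO(X_g)^\iota$. They embed $X_g/\iota$ as a closed subvariety $Z_\eta\subset\A_N$. Under this embedding, the Goldman bracket is the reflection bracket up to a constant factor, and $\sigma_j$ is a Dehn twist along $\gamma_j\gamma_{j+1}^{-1}$ \cite{NR,ChF}. These twists generate the centralizer of $\iota$, whose quotient by $\iota$ is $\Mod_{0,N}$ \cite{FM}.

\subsection{Hamiltonian reduction}

\begin{theorem}\label{th:reduction}
Let $g=n-1\ge2$ and $C=(-1)^g$. Let $\RR\subset Y_\theta$ be the locus $\rank(U+U^\T)\le4$.
\begin{itemize}
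\item[\rm(i)] $\RR$ is irreducible and coisotropic, of codimension $(g-2)(g-3)/2$. It meets the cluster torus $\TT_\theta$, where it is given by $\rank(\mathbb A+\mathbb A^\T)\le4$ for the upper left $n\times n$ block $\mathbb A$ of $U$.
\item[\rm(ii)] For one choice of the sign $\eta$, the map $\pi$ sends $\RR$ onto $X_g/\iota$, equivariantly for $\Mod_{0,N}$. The fiber over a point of rank $r$ is the Lagrangian Grassmannian of $\CC^{2(n-r)}$.
\item[\rm(iii)] The generic fibers are the null leaves of $\RR$, the reduced bracket is the Goldman bracket, and $\OO(\RR)=\OO(X_g)^\iota$.
\item[\rm(iv)] Every point of $\RR$ over the Teichm\"uller space lies in a cluster chart.
\end{itemize}
\end{theorem}

\begin{proof}
Here $t=-1$. For $U\in\A_N$ put $K=\ker(U+U^\T)=\ker(S+1)$ and $I=\operatorname{im}(S+1)$. Let $r=\dim I$ be the rank of $U+U^\T$.

\emph{The fibers.} If $U\in\pi(\wh Y_{-1})$, then $I\subset K$ by Lemma~\ref{lm:smooth}(i). Conversely, suppose $I\subset K$. The form $U$ is skew on $K$. We have $U(k,(S+1)x)=0$ for $k\in K$, so by dimension $I$ is the orthogonal of $K$. Thus $K/I$ is symplectic of dimension $2(n-r)$. Conditions \eqref{def} say that $W$ is an isotropic subspace of $K$ of dimension $n$. These subspaces correspond to the Lagrangian subspaces of $K/I$. So $\pi(\wh Y_{-1})$ is given by $I\subset K$, and the fibers are as stated in (ii).

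\emph{The image.} Let $s_k$ be the reflection in $e_k$ for the form $U+U^\T$. The classical formula for a Coxeter element is $s_1\cdots s_N=-S$. So $I\subset K$ means that $s_1\cdots s_N$ acts trivially on $V/K$.

The reflection of $\CC^4$ in $M_k\in SL_2$ is $X\mapsto-M_k\overline XM_k$. The product of these $N$ reflections is
\[
X\mapsto(M_1M_2^{-1}\cdots M_N^{-1})\,X\,(M_1^{-1}M_2\cdots M_N)^{-1}.
\]
It is the identity exactly when \eqref{faces} holds with $\eta=\pm1$.

Given a solution of \eqref{faces}, the map $e_k\mapsto M_k$ intertwines the reflections, and its kernel lies in $K$. Hence $I\subset K$ and $r\le4$. Conversely, if $I\subset K$ and $r\le4$, embed $V/K$ isometrically in $\CC^4$. The images $M_k$ of the $e_k$ have determinant one. The reflections in them fix the orthogonal complement of $V/K$, so \eqref{faces} holds. Therefore the locus $r\le4$ in $\wh Y_{-1}$ is $\pi^{-1}(Z_1)\cup\pi^{-1}(Z_{-1})$.

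Each $\pi^{-1}(Z_\eta)$ is connected, since $\pi$ is proper with connected nonempty fibers over $Z_\eta$. The map $e_1\mapsto-e_1$ exchanges these two sets, and it exchanges the two components of $\wh Y_{-1}$. So $\RR=\pi^{-1}(Z_\eta)$ for one sign $\eta$. This proves (ii).

\emph{The local structure.} For $(F,W)\in\mathcal E_{-1}$, the form $F+F^\T$ descends to $V/W$. This defines a surjection of vector bundles from $\mathcal E_{-1}$ to the symmetric forms on $V/W$. By Lemma~\ref{lm:smooth}(ii), $\RR$ has, up to smooth morphisms, the local structure of the variety of symmetric $n\times n$ matrices of rank at most $4$. So $\RR$ is normal of codimension $c=(n-3)(n-4)/2$, and its generic rank is $\min(n,4)$. Being connected, it is irreducible.

The flows of the $\xi_j$ preserve the rank, so $\RR$ meets $\TT_\theta$ by Lemma~\ref{lm:flow}(i). On $\TT_\theta$ we have $\Delta_{n+1}\ne0$, so $e_1,\dots,e_n$ give a basis of $V/W$. Hence $r=\rank(\mathbb A+\mathbb A^\T)$ there.

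\emph{The reduction.} At a generic point of $\RR$, let $T$ be the tangent space of $\RR$, and let $T_0$ be that of the fiber of $\pi$. Then $\dim T_0=c$. Let $H$ be the span of the Hamiltonian vectors of the $G_{j,k}$. These are braid translates of $\xi_1$, so $H\subset T$. The map $\pi$ is Poisson and the Goldman bracket is nondegenerate, so $T=H+T_0$.

The space $T_0$ is orthogonal to $H$, because the $G_{j,k}$ are constant on fibers. It is also isotropic, because a Lagrangian Grassmannian has no nonzero holomorphic $2$-forms. Thus $T_0\subset T^\perp$, and both have dimension $c$. So $T^\perp=T_0\subset T$. This shows that $\RR$ is coisotropic and that the generic fibers are its null leaves. The reduced bracket is the Goldman bracket, since $\pi$ is Poisson. Since $X_g/\iota$ is normal and $\pi$ is proper with connected fibers, $\OO(\RR)=\OO(X_g)^\iota$. This proves (i) and (iii).

For a lift of a Fuchsian representation, all $G_{j,j+1}$ are real of absolute value greater than $2$. So (iv) follows from Theorem~\ref{th:cluster}(iv).
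\end{proof}

\begin{corollary}\label{co:faithful}
For every $n\ge3$, the group $\Mod_{0,2n}$ embeds into the cluster modular group of $Q_n$.
\end{corollary}

\begin{proof}
A mapping class that fixes all $y_u$ fixes all $G_{j,j+1}^2$. By Theorem~\ref{th:reduction}, its lift to $\Sigma$ preserves the length function of each loop $\gamma_j\gamma_{j+1}^{-1}$. Distinct simple loops have distinct length functions, so the lift preserves each of these loops up to isotopy. By the Birman--Hilden theorem \cite{FM}, the mapping class preserves each arc of the corresponding chain on the sphere. The chain contains all punctures and its complement is a disc, so the mapping class is trivial.
\end{proof}

For $g=2$ and $g=3$ the codimension in Theorem~\ref{th:reduction} is zero. For $g=2$, where $\iota$ acts trivially on $X_2$, we recover the $X_7$ chart of \cite{CS}. For $g=4$ the locus $\RR$ is the hypersurface $\det(\mathbb A+\mathbb A^\T)=0$ considered there.

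\subsection{Genus three}

We first identify $Q_4$ with the extended $SL_4$ quiver of \cite[Section~8.1]{CS}, keeping the names of the vertices used there. Consider the maximal weakly separated collection
\[
\begin{array}{llll}
a_1=1238\sim4567,&a_2=1278\sim3456,&a_3=1678\sim2345,&a_t=5678\sim1234,\\
b_1=1237,&b_2=1267,&b_3=1567,\\
c_1=1236,&c_2=1256,&c_3=2567,\\
d_1=1235,&d_2=2356,&d_3=3567.
\end{array}
\]
Our rule gives the following arrows, which are exactly those of that quiver:
\[
\begin{array}{llll}
a_1\to a_2,a_t;&a_2\to a_3,b_1,d_3;&a_3\to a_t,b_2,d_2;&a_t\to b_3,d_1;\\
b_1\to a_1,b_2;&b_2\to a_2,b_3,c_1;&b_3\to a_3,c_3;\\
c_1\to b_1,c_2;&c_2\to b_2,d_2;&c_3\to c_2,d_3;\\
d_1\to a_3,c_1;&d_2\to a_2,c_3,d_1;&d_3\to a_1,d_2.
\end{array}
\]
We use the same letters for the variables $y_u$. Their product $C$ is the Casimir element of \cite{CS}. Formula \eqref{G} gives
\[
G_{4,8}=\theta^4\frac{\Delta_{5678}}{\Delta_{4567}}+\theta^2\frac{\Delta_{3567}\Delta_{1237}}{\Delta_{3456}\Delta_{1238}}
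+\frac{\Delta_{2356}\Delta_{1267}}{\Delta_{2345}\Delta_{1278}}+\theta^{-2}\frac{\Delta_{1235}\Delta_{1567}}{\Delta_{1234}\Delta_{1678}}
+\theta^{-4}\frac{\Delta_{4567}}{\Delta_{5678}}=\langle a_1a_2a_3a_t\rangle .
\]
This is the function called $G_B$ in \cite{CS}. Telescoping three-term Pl\"ucker relations, as in \eqref{tel}, gives
\begin{align*}
G_{1,2}&=\theta\frac{\Delta_{2567}}{\Delta_{1567}}+\theta\frac{\Delta_{1267}\Delta_{5678}}{\Delta_{1567}\Delta_{1678}}
+\theta^{-1}\frac{\Delta_{1235}\Delta_{3456}}{\Delta_{2345}\Delta_{2356}}
+\theta^{-1}\frac{\Delta_{1256}\Delta_{3567}}{\Delta_{2356}\Delta_{2567}}+\theta^{-1}\frac{\Delta_{1567}}{\Delta_{2567}}\\
&=\langle b_3a_3d_2c_3\rangle,
\end{align*}
and likewise $G_{2,3}=\langle c_3c_2b_2a_2d_3\rangle$ and $G_{3,4}=\langle d_3d_2d_1c_1b_1a_1\rangle$. Shifting all indices by $4$ gives $G_{5,6},G_{6,7},G_{7,8}$, which are the functions $\wt G_{1,2},\wt G_{2,3},\wt G_{3,4}$ of \cite{CS}.

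The chain of seven functions in \cite{CS} is thus $G_{1,2},G_{2,3},G_{3,4},G_{4,8},G_{7,8},G_{6,7},G_{5,6}$. It is obtained from the standard chain by a half-twist of the last four strands. So the $8\times8$ matrix that \cite{CS} builds from this chain is a braid translate of $U$, up to reversing the order of the basis. (Reversing the order accounts for the choice of sign of the bracket.) In particular, its symmetrization has the same rank as $U+U^\T$.

The conjecture of \cite[Section~8.2]{CS} consists of the description of the quotient in (i) below, together with statements (ii) and (iii).

\begin{theorem}\label{th:three}
Let $n=4$.
\begin{itemize}
\item[\rm(i)] For $C=-1$, the map $\pi:Y_\theta\to X_3/\iota$ is a projective symplectic resolution, and $\mathcal U_\theta=\OO(X_3)^\iota$. In particular, $\TT_\theta\to X_3/\iota$ is a birational Poisson morphism.
\item[\rm(ii)] For every $\iota$-invariant closed geodesic $\gamma$ there is an element $G_\gamma\in\ZZ_{\ge0}[a_1^{\pm1/2},\dots,a_t^{\pm1/2}]$ of the upper cluster algebra, positive in every seed, which at $C=-1$ is the trace along $\gamma$. At $C=-1$ these elements satisfy the skein relations and the Goldman bracket.
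\item[\rm(iii)] The condition $\rank(U+U^\T)\le4$ holds if and only if $C=-1$.
\end{itemize}
\end{theorem}

\begin{proof}
For $C=-1$ we have $\RR=Y_\theta$, and the generic fiber of $\pi$ is a point. So (i) follows from Theorems~\ref{th:cluster} and~\ref{th:reduction}. For $C\ne-1$ the operator $S+1$ is invertible by Lemma~\ref{lm:smooth}(i), so the rank is $8$. This proves (iii).

For (ii), let first $\gamma$ be simple and non-separating. It covers an arc between two branch points, so we can take for $G_\gamma$ a braid translate of $G_{1,2}$ and apply Theorem~\ref{th:cluster}(iii).

We claim that, in general, the trace along $\gamma$ is an integer polynomial in the $G_{j,k}$. By the Chebyshev recursion we may assume that $\gamma$ is primitive. The reflections in the $M_k$ define a representation in $O_4$ of the orbifold group of $\Sigma/\iota$. An element of $\pi_1(\Sigma)$ acts by $X\mapsto AXA'$, where $\pm A$ is its holonomy. Some lift of $\iota$ preserves the axis of $\gamma$, and there are two cases.

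If the lift reverses the axis, then $\gamma$ is a product of two half-turns. These act as reflections in vectors $M,M'$ obtained from the $M_k$ by applying reflections. The trace along $\gamma$ is $\pm(M,M')$, which lies in $\ZZ[G_{j,k}]$.

Otherwise $\gamma=\delta^2$ for a lift $\delta$ of $\iota$. It acts by $X\mapsto A\overline XA'$ with $A,A'\in SL_2$. The holonomy of $\gamma$ is $\pm A\overline{A'}$, and the trace of $\delta$ on $\CC^4$ is $-\tr A\overline{A'}$. The trace of a product of reflections in the $M_k$ lies in $\ZZ[G_{j,k}]$. This proves the claim.

Now replace each negative coefficient $-m$ of this polynomial by $mC$. The result is unchanged at $C=-1$. Since $C$ is a monomial in every seed, the result has the required positivity by Theorem~\ref{th:cluster}(iii). The last assertion of (ii) follows from (i).
\end{proof}

\begin{remark}
If $\gamma$ is separating or not simple, the element $G_\gamma$ constructed above depends on the chosen polynomial when $C\ne-1$. We make no claim about a canonical positive choice for such curves.
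\end{remark}

\section{Conclusion}

We close with some questions that the construction raises.
\begin{itemize}
\item The quiver $Q_n$ can be quantized by the general method of \cite{FG}. We expect the $G_{j,k}$ to generate a quotient of the nonstandard quantum group $U'_q(\mathfrak{so}_{2n})$. For $n=4$ this should be a genus three counterpart of the algebra studied in \cite{flower}, with $C$ as its second parameter.
\item The matrices $U$ considered here are those for which $S$ has two eigenvalues. Gluing several Grassmannians along their frozen vertices should give cluster structures on other non-generic symplectic leaves of $\A_N$, interpolating between $Q_n$ and the quiver of \cite{CS0} for the generic leaves.
\item Different hyperelliptic involutions give different atlases for quotients of $X_3$. It would be interesting to find the transformations that relate them, and so to describe the whole mapping class group of genus three.
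\end{itemize}

\end{document}
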